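\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\len}{\mathrm{Len}}
\newcommand{\p}{\mathsf{p}}
\newcommand{\bb}{\mathbf{b}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title[Continuum limit of the white-noise isoperimetric ratio]{Continuum limit and fluctuations of the planar white-noise isoperimetric ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $I_L$ be the largest ratio between the white noise enclosed by a closed polygon and its length, over polygons with sides at least $1$ in a disc of radius $L$. Cheng, Otto and Palmieri determined the leading order of $I_L$ and raised the possibility of Gumbel-type fluctuations. We prove that $\ln^{1/4}L\,(I_L-\E I_L)$ converges in law, with all moments. In fact the ultraviolet cutoff can be removed for a fixed noise: after a deterministic renormalization, the ratio converges in every $L^p$, and the normalized winding numbers of the optimal curves converge weakly. The limit law is not of Gumbel type. Its left tail is doubly exponential, but its right tail is $\exp(-t^{3/2+o(1)})$. The proof shows that coarse-graining forgets everything about the small scales except one number, the effective line tension.
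\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{The isoperimetric ratio and its continuum limit}

Let $\xi$ be a white noise on $\R^2$. An oriented closed polygonal curve $\gamma$, which may intersect itself, has a length $\len(\gamma)$ and a winding number $w_\gamma$, and it collects the noise $W(\gamma):=\int w_\gamma\,\xi$. By a \emph{domain} we mean a bounded convex set with non-empty interior. For a domain $\Omega$ and a cutoff $\delta>0$ we study
\begin{align*}
I(\Omega,\delta):=\sup\Big\{\frac{W(\gamma)}{\len(\gamma)}~\Big|~\gamma\subset\Omega\mbox{ closed polygonal curve with sides}\ge\delta\Big\}.
\end{align*}
Numerator and denominator scale in the same way, so that $I(\lambda\Omega,\lambda\delta)=_{\rm law}I(\Omega,\delta)$. In particular $I_L:=I(B_L,1)$ has the law of $I(B_1,1/L)$.

\medskip

The ratio diverges as $\delta\downarrow0$, at a rate which is described by a linearized problem. Let $A_l$ be the maximum of
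\begin{align*}
\frac1l\Big(\int_0^ldx\int_0^{h(x)}dy\,\xi-D(h)\Big),\qquad D(h):=\frac12\int_0^l(h')^2,
\end{align*}
over continuous $h$ that vanish at $0$ and $l$ and are linear on the intervals of some partition into intervals of length $\ge1$. We write $\|Y\|_s:=\inf\{N>0\,|\,\E\exp(|Y/N|^s)\le e\}$. The next statement is all that we use from earlier work on this model.

\begin{theorem}[{Cheng--Otto--Palmieri \cite[Theorems 2, 3 and Subsection 1.2]{COP}}]\label{T:A}
There is $a^*\in(0,\infty)$ such that, with $\beta:=\frac43a^*$,
\begin{align*}
\sup_{l\ge1}\|A_l-a^*\ln l\|_{3/2}<\infty,\quad
\lim_{L\uparrow\infty}\frac{\E I_L}{\ln^{3/4}L}=\beta^{3/4},\quad
\sup_{L\ge1}\|I_L-\E I_L\|_2<\infty.
\end{align*}
\end{theorem}

The same paper bounds the standard deviation of $I_L$ by $C(\ln\ln L)\ln^{-1/4}L$. It leaves open whether this is sharp and whether the fluctuations have a limit. Our main result is that the cutoff can be removed altogether. Set
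\begin{align*}
S(\Omega,\delta):=I(\Omega,\delta)^{4/3}\qquad\mbox{and}\qquad m_\delta:=\E S(B_1,\delta),
\end{align*}
so that $m_\delta=(\beta+o(1))\ln(1/\delta)$ by Theorem~\ref{T:A}.

\begin{theorem}\label{T:1}
For every domain $\Omega$ there is a random variable $X(\Omega)$, measurable with respect to the noise in $\Omega$, such that
\begin{align*}
S(\Omega,\delta)-m_\delta\longrightarrow X(\Omega)\qquad\mbox{as $\delta\downarrow0$, in $L^p$ for every $p<\infty$.}
\end{align*}
Its law is invariant under rigid motions of $\Omega$, and for every $\lambda>0$
\begin{align}\label{scal}
X(\lambda\Omega)=_{\rm law}X(\Omega)+\beta\ln\lambda,\qquad m_{\delta/\lambda}-m_\delta\to\beta\ln\lambda.
\end{align}
\end{theorem}

\begin{corollary}\label{C:1}
As $L\uparrow\infty$, in law and with all moments,
\begin{align*}
\ln^{1/4}L\,\big(I_L-\E I_L\big)\longrightarrow\tfrac34\beta^{-1/4}X(B_1).
\end{align*}
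In particular $\ln^{1/2}L\,{\rm Var}\,I_L$ has a limit in $(0,\infty)$.
\end{corollary}

Here is the picture behind the theorem. The inequality $I>\sigma$ says that some loop has negative energy $\sigma\len-W$. For large tension $\sigma$, a piece of curve of length $r$ moves sideways by about $\sigma^{-2/3}r$ and thereby gains about $\sigma^{-1/3}r$. Seen from scale $r$, the curve thus has a reduced tension $\sigma(r)$, and the mechanism of \cite{COP} suggests
\begin{align*}
\frac{d\sigma(r)}{d\ln r}\approx-a^*\sigma(r)^{-1/3},\qquad\mbox{that is,}\qquad\sigma(r)^{4/3}\approx\sigma^{4/3}-\beta\ln\frac r\delta.
\end{align*}
Negative loops appear where $\sigma(r)$ is of order one. So the fluctuations of $S$ should be decided on a bounded number of macroscopic scales, on which the problem is fully nonlinear.

\medskip

The difficulty lies in the other scales. On each of them the linearization is expected to leave an error of order $\sigma(r)^{-4/3}$, and these errors are not summable. We do not estimate them. We show that coarse-graining contracts every perturbation except a change of tension. Whatever the small scales produce is therefore, up to $o(1)$, deterministic, and it is absorbed in $m_\delta$.

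\subsection{Tails of the limit law}

In \cite[Theorem 4]{COP} the right tail of the fluctuations is bounded by an exponential and the left tail by a double exponential. The authors note that sharpness of these bounds would point to a Gumbel-type limit. It turns out that only the second bound has the right form.

\begin{theorem}\label{T:2}
Let $X:=X(B_1)$. As $t\uparrow\infty$,
\begin{gather}
\exp\big(-(2\pi+o(1))t^{3/2}\big)\le\PP(X>t)\le\exp\big(-t^{3/2}/\ln^{11}t\big),\label{right}\\
\PP(X\le-t)=\exp\Big(-\exp\big((2/\beta+o(1))t\big)\Big).\label{left}
\end{gather}
\end{theorem}

Hence the limit is neither a Gumbel law nor a randomly shifted one. The constant $2\pi$ comes from the classical isoperimetric inequality.

\subsection{The optimal curves}

The optimal curves have a limit as well, in the following weak sense.

\begin{theorem}\label{T:3}
Let $\gamma_\delta$ be random curves which are admissible in $I(\Omega,\delta)$ and for which $\ln^{1/4}(1/\delta)\big(I(\Omega,\delta)-W(\gamma_\delta)/\len(\gamma_\delta)\big)\to0$ in probability. Then for every $f\in L^2(\R^2)$
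\begin{align*}
\frac{\ln^{1/4}(1/\delta)}{\len(\gamma_\delta)}\int w_{\gamma_\delta}f\longrightarrow G(f)\qquad\mbox{in probability},
\end{align*}
where $G(f)$ is the derivative of $\frac34\beta^{-1/4}X(\Omega)$ with respect to the noise in the direction $f$. If $\mathcal D$ is a countable dense $\mathbb Q$-subspace of $L^2$, then almost surely $G$ does not vanish identically on $\mathcal D$.
\end{theorem}

We obtain no rate of convergence in these theorems, and no expansion of $m_\delta$ up to $o(1)$.

\section{Motivations and context}

\subsection{Optimal matching and the random-field Ising model}

The ratio $I_L$ is a Gaussian version of the dual of the min-max matching problem. The order $\ln^{3/4}L$ of the latter is due to Leighton and Shor \cite{LS}, and its leading constant was identified in \cite{COP,COPW}. The ratio also controls the length at which the boundary condition stops being felt by the ground state of the planar random-field Ising model. That this length is finite is the theorem of Aizenman and Wehr \cite{AW}, and Ding and Wirth \cite{DW} found the order of its logarithm.

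\medskip

In that language, Theorem~\ref{T:1} constructs a zero-temperature continuum limit on the scale of the correlation length, for the threshold at which the first droplet appears. The continuum limits in \cite{BS,HPX} concern a different regime, near the critical temperature. We do not treat the Poisson or the lattice model here.

\subsection{The linearized action}

Otto, Palmieri and Wagner \cite{OPW} proved that the linearized action grows logarithmically with a deterministic prefactor. Otto and Palmieri \cite{OP} reduced the error to $O(1)$, which is optimal by Dembin, Elboim and Peled \cite{DEP}, and suggested that a renormalization might remove the cutoff. From \cite{OPW,OP} we borrow two ideas: estimates which are uniform in the endpoints, and the counting of coarse paths by their second differences. Our flatness lemma is a variant of the regularity theory of Ried and Wagner \cite{RW} and of \cite{COP}.

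\subsection{Gaussian maxima and random metrics}

For the maximum of the planar Gaussian free field, tightness is due to Bramson and Zeitouni \cite{BZ}, and convergence in law to Bramson, Ding and Zeitouni \cite{BDZ}. Corollary~\ref{C:1} is the counterpart of the second result, and our proof of tightness uses the argument of Dekking and Host \cite{DH}.

\medskip

The core of our proof is closer to the uniqueness of the Liouville quantum gravity metric, by Gwynne and Miller \cite{GM} and by Ding and Gwynne \cite{DG}. From there comes the idea of improving two-sided comparison constants by steering a geodesic with a Cameron--Martin shift. Counting local modifications along a geodesic goes back to van den Berg and Kesten \cite{BK}. Unlike in \cite{GM,DG}, there is no scale-invariant limit to work with here, since the effective tension changes with the scale. We therefore apply the contraction at finite cutoff and repeat it along the entire flow.

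\section{Strategy of the proof}

This section states the intermediate results and deduces Theorem~\ref{T:1}. The remaining proofs are in Section~\ref{S:details}. The letter $C$ and the symbols $\lesssim$, $O(\cdot)$ refer to universal constants, and $\Omega^\rho$ is the $\rho$-neighborhood of $\Omega$.

\subsection{Media and their coarse-graining}

We fix a version of $W$ on oriented triangles which is continuous in the vertices, and we identify the noise with this function. Then $\xi+f$ is defined pathwise for $f\in L^2_{\rm loc}$. A subscript indicates the noise when it is not $\xi$. Let $\omega(z,z')$ be the noise of the triangle $(0,z,z')$. For an open path $\gamma=(z_0,\dots,z_n)$ let $W(\gamma)$ be the noise of the curve closed by $[z_n,z_0]$, so that
\begin{align*}
W(\gamma)=\sum_i\omega(z_{i-1},z_i)-\omega(z_0,z_n).
\end{align*}
We need a class of models which is stable under coarse-graining.

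\begin{definition}
A \emph{medium} of mesh $r$ is a random, lower semicontinuous and locally bounded function $F(z,z')$ on the pairs with $r\le|z-z'|\le2r$, called \emph{steps}, such that\footnote{All suprema and selections below are universally measurable, and we work with the completed probability space.}
\begin{itemize}
\item[(M1)] $F(z,z')$ is determined by the noise in $B_{10r}(z)$, through a rule which commutes with translations and rotations;
\item[(M2)] $|F_{\xi+f}(z,z')-F_\xi(z,z')|\le16r^2\sup_{B_{10r}(z)}|f|$.
\end{itemize}
\end{definition}

A \emph{chain} is a path made of steps. Its energy is $E(\gamma):=\sum_i(F-\omega)(z_{i-1},z_i)$. For $|z-z'|\ge r$ we define
\begin{align*}
d(z,z'):=\min\{E(\gamma)~|~\gamma\mbox{ chain from $z$ to $z'$},\ \len(\gamma)\le2|z-z'|\},
\end{align*}
and we call minimizers \emph{geodesics}. The combination $d+\omega=\min(\sum F-W(\gamma))$ depends only on the noise within distance $2|z-z'|+10r$ of $z$. For $R\ge8r$, the \emph{coarse-grained medium} is
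\begin{align*}
F^R:=d+\omega\qquad\mbox{on the pairs with }R\le|z-z'|\le2R.
\end{align*}
All these notions are compatible with dilations.

\medskip

The basic example is the polygon medium $P_{\sigma,\delta}(z,z'):=\sigma|z-z'|$ of mesh $\delta$, whose distance we denote by $d_{\sigma,\delta}$. We call a medium \emph{unstable in $\Omega$} if the energies of chains with vertices in $\Omega$ are not bounded below. For a domain of diameter $\ge5\delta$,
\begin{align}\label{unst}
I(\Omega,\delta)>\sigma\quad\Longleftrightarrow\quad P_{\sigma,\delta}\mbox{ is unstable in }\Omega.
\end{align}
Indeed, a loop of negative energy can be subdivided into steps and repeated. Conversely, any chain can be closed at a bounded cost by two sides of length $\ge\delta$.

\medskip

We say that a ball $B$ is \emph{$(\sigma,\eta)$-calm} for a medium $F$ of mesh $r$ if
\begin{align*}
I(B,r)\le\eta\sigma\quad\mbox{and}\quad\big|F(z,z')-\sigma|z-z'|\big|\le\eta\sigma|z-z'|\quad\mbox{for all steps in $B$.}
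\end{align*}
Here $\eta$ is always below a small universal constant.

\begin{lemma}\label{L:flat}
Let $B_{3\rho}(z_0)$ be $(\sigma,\eta)$-calm and let $z,z'\in B_\rho(z_0)$ with $|z-z'|\ge r$. Then
\begin{align*}
(d+\omega)(z,z')=(1+O(\eta))\sigma|z-z'|,
\end{align*}
and $d(z,z')\le E(\gamma)$ for every chain $\gamma$ from $z$ to $z'$ in the calm ball. A geodesic has length $\le(1+C\eta)|z-z'|$, and each of its steps makes an angle $\lesssim\sqrt\eta\ln(2|z-z'|/r)$ with $z'-z$.
\end{lemma}

Thus, well inside a calm ball, $d$ satisfies the triangle inequality and is additive along a geodesic cut at its vertices. We use both facts without further mention. Comparing the geodesics for two tensions, we also obtain there
\begin{align}\label{tension}
(d_{\sigma',\delta}-d_{\sigma'',\delta})(z,z')=(1+O(\eta))(\sigma'-\sigma'')|z-z'|\quad\mbox{if }|\sigma'-\sigma|,|\sigma''-\sigma|\le\eta\sigma.
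\end{align}

\begin{lemma}\label{L:cg}
$F^R$ is a medium of mesh $R$. If $F^R$ is unstable in $\Omega$, then $F$ is unstable in $\Omega^{2R}$. If $F$ is unstable in $\Omega$ and $B_{10R}(z)$ is calm for every $z\in\Omega$, then $F^R$ is unstable in $\Omega$.
\end{lemma}

\subsection{The running tension}

Up to and including Lemma~\ref{L:step}, we work with a large $\sigma$ and with lengths between $\sigma^{-K}$ and $\sigma^K$, for a fixed exponent $K$. The meaning of ``large $\sigma$'' and of $o(1)$ may depend on $K$ and on a tolerance $\epsilon$. Universal constants depend on neither. We set
\begin{align*}
\eta:=\ln^{-4}\sigma,\qquad\p(\sigma):=\exp(-\sigma^2/\ln^9\sigma),
\end{align*}
and calm means $(\sigma,\eta)$-calm. An event is \emph{negligible} if its probability is at most $\sigma^{K'}\p(\sigma)$, with $K'$ depending only on $K$ and $\epsilon$. A union of polynomially many negligible events is negligible. By Theorem~\ref{T:A}, for any fixed $c,K'>0$ and large $\sigma$,
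\begin{align}\label{calm}
\PP\big(I(B_{\sigma^{K'}r},r)>c\eta\sigma\big)\le\p(\sigma).
\end{align}
In this range of scales, the angles in Lemma~\ref{L:flat} are $\lesssim K/\ln\sigma$.

\medskip

Fix $\delta\in[\sigma^{-K},1]$ and define the running tension $\tau(l):=\sigma-a^*\sigma^{-1/3}\ln(l/\delta)$.

\begin{definition}
A medium with mesh in $[\sigma^{-K},1]$ is \emph{regular} if $B_{\sigma^K}$ is calm outside a negligible event, and if for $10\le|u-v|\le\sigma^{K-1}$
\begin{align*}
Z(u,v):=\min\Big\{\sigma^{1/3}\Big|\frac{(d+\omega)(u,v)}{|u-v|}-\tau(|u-v|)\Big|,\ \sigma^{4/3}\Big\}\quad\mbox{has}\quad\|Z(u,v)\|_1\le C_0.
\end{align*}
Here $C_0$ is the universal constant provided by Lemma~\ref{L:reg}.
\end{definition}

By Lemma~\ref{L:flat}, the truncation at $\sigma^{4/3}$ is inactive well inside a calm ball. We say that a medium $F$ of mesh $r$ is \emph{$\epsilon$-close to $(\sigma,\delta)$ with error probability $q$} if, outside an event of probability at most $q$,
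\begin{align*}
|F-P^r_{\sigma,\delta}|(z,z')\le\epsilon\sigma^{-1/3}|z-z'|\qquad\mbox{for all steps with }z\in B_r.
\end{align*}

\begin{lemma}\label{L:reg}
For large $\sigma$ the following media are regular:
\begin{itemize}
\item[(a)] $P_{\tau(\delta'),\delta'}$, for every $\delta'\in[\sigma^{-K},1]$;
\item[(b)] if $\delta\le1/\sigma$, every medium of mesh $1$ which is $1$-close to $(\sigma,\delta)$ with error probability $\p(\sigma)$.
\end{itemize}
\end{lemma}

\subsection{The environment along a geodesic}\label{SS:blocks}

Regularity concerns fixed endpoints, whereas a geodesic selects the points it visits. We deal with this in two stages. Fix lengths $L\le\sigma^{K-2}$ and $l\ge\sigma^3$ with $N:=\lfloor L/l\rfloor\ge\sigma^3$, and set
\begin{align*}
\alpha:=\sigma^{-2/3},\qquad\theta:=\ln^{-1/2}\sigma.
\end{align*}
A \emph{block} is a triple of integers $b=(i,k,k')$ with $0\le i<N$, $\alpha l|k|\le L$ and $\alpha|k'-k|\le\theta$. There are polynomially many blocks. The coordinates $(x,y)$ of $b$ are defined by the map
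\begin{align*}
(x,y)\mapsto\Big(l(i+x),\ \alpha l\big(k+(k'-k)x+y\big)\Big).
\end{align*}
We call $x$ the abscissa, $y$ the height, and $\{y=0\}$ the axis, whose unit tangent is $\mathbf t$. For a pair $(u,v)$ we write $\Delta x,\Delta y$ for the increments of these coordinates. Lengths $|u-v|$ and slopes always refer to the original coordinates.

\medskip

Let $\hat\omega(u,v)$ be $\sigma^{1/3}/l$ times the noise of the trapezoid $(u,v,\bar v,\bar u)$, where the bar denotes vertical projection onto the axis. We define
\begin{align*}
\hat d(u,v)&:=\frac{\sigma^{1/3}}l\big((d+\omega)(u,v)-\tau(l)\,\mathbf t\cdot(v-u)\big)-\hat\omega(u,v),\\
Q(u,v)&:=\frac{\sigma^{1/3}}l\,\tau(l)\big(|v-u|-\mathbf t\cdot(v-u)\big)\ge0.
\end{align*}
The function $\hat d$ differs from $\sigma^{1/3}d/l$ by an expression $\phi(v)-\phi(u)$ which does not depend on the medium. So it inherits the triangle inequality and the additivity. By Taylor's formula,
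\begin{align}\label{Q}
Q(u,v)=\big(\tfrac12+o(1)\big)\frac{(\Delta y)^2}{\Delta x}\qquad\mbox{if $\Delta x>0$ and $[u,v]$ has slope $O(\theta)$.}
\end{align}

\begin{lemma}\label{L:unif}
Let $F$ be regular, $b$ a block and $1\le H\le1/\alpha$. There is a random variable $Z_{b,H}\ge0$ with $\|Z_{b,H}\|_1\lesssim H$, determined by the noise in a strip $\{|x|\le C_*\}$ with $C_*\ge1$ universal, such that if $B_{\sigma^K}$ is calm,
\begin{align*}
|\hat d-Q|(u,v)\le Z_{b,H}(\Delta x)^{1/3}
\end{align*}
for all $u,v\in[-2,2]\times[-H,H]$ with $\Delta x\ge1/\sigma$ and $\alpha|\Delta y|\le\Delta x$.
\end{lemma}

If $B_{\sigma^K}$ is calm, a geodesic from $0$ to $(L,0)$ is the graph of a function $h$ with $|h'|\le\theta/2$. Its blocks are $b_i:=(i,k_i,k_{i+1})$, where $k_i:=\lfloor h(il)/(\alpha l)\rfloor$. Let $z_i$ be its vertex closest to the vertical line through $(il,0)$. In the coordinates of $b_i$, the vertices $z_i$ and $z_{i+1}$ have abscissas $o(1)$ and $1+o(1)$, and heights in $[-2,2]$. The next lemma says that a geodesic cannot concentrate on atypical blocks.

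\begin{lemma}\label{L:samp}
There is a universal $C_1$ with the following property. Let $F$ be regular. For every block $b$ let $U_b\ge0$ be determined by the noise in its strip $\{|x|\le C_*\}$, with $\|U_b\|_1\le1$. Then outside a negligible event, every geodesic from $0$ to $(L,0)$ satisfies $\sum_{i<N}U_{b_i}\le C_1N$.
\end{lemma}

\subsection{Contraction}

Let $F_1,F_2$ be two regular media, for the same $\sigma$ and $\delta$. We monitor the gap
\begin{align*}
g(u,v):=\sigma^{1/3}\,\frac{(d_1-d_2)(u,v)}{|u-v|}.
\end{align*}
We write $\mathsf B(l_0,\mu^-,\mu^+)$ for the statement that, outside a negligible event,
\begin{align*}
\mu^-\le g(u,v)\le\mu^+\qquad\mbox{for all $u\in B_1$ and }l_0\le|u-v|\le\sigma^{K-2}.
\end{align*}
By stationarity it then holds for all $u\in B_{\sigma^K}$.

\begin{lemma}\label{L:imp}
For large $\sigma$ the following hold.
\begin{itemize}
\item[(a)] $\mathsf B(\sigma^7,-C_2,C_2)$ is true for a universal $C_2$.
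\item[(b)] For every $\epsilon>0$ there is $c(\epsilon)>0$, independent of $K$, with this property. If $\mathsf B(l_0,\mu^-,\mu^+)$ is true with $l_0\ge\sigma^7$, $|\mu^\pm|\le C_2$ and $\mu^+-\mu^-\ge\epsilon$, then $\mathsf B(\sigma^5l_0,\mu^-+c(\epsilon),\mu^+)$ or $\mathsf B(\sigma^5l_0,\mu^-,\mu^+-c(\epsilon))$ is true.
\end{itemize}
\end{lemma}

Part (b) is the heart of the paper. By rotation invariance, the gap across a short segment has the same law in every block. Say that it exceeds $\frac12(\mu^-+\mu^+)$ with probability at least $\frac12$. A $d_1$-geodesic gains over the lower bound $\mu^-$ whenever it runs along such a segment, but it might systematically avoid them. To exclude this, we dig two potential wells at the ends of the segment. They attract the geodesic, and they change the probability of the configuration only by a bounded factor.

\medskip

Applying (b) at most $\lceil2C_2/c(\epsilon)\rceil$ times, we obtain the following.

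\begin{proposition}\label{P:contr}
For every $\epsilon>0$ there is $\kappa(\epsilon)\ge7$ such that, for $K\ge\kappa(\epsilon)+5$ and large $\sigma$, any two regular media satisfy $\mathsf B(\sigma^{\kappa(\epsilon)},\mu-\epsilon,\mu+\epsilon)$ for some deterministic $\mu\in[-C_2,C_2]$.
\end{proposition}

\subsection{Change of the cutoff}

By \eqref{tension}, the constant $\mu$ amounts to a change of tension. A medium close to a polygon medium is therefore, after coarse-graining, even closer to a polygon medium, whose cutoff we are free to increase.

\begin{lemma}\label{L:step}
Let $\epsilon\in(0,1]$ and $\kappa:=\kappa(\epsilon/4)$. For large $\sigma$ and any $\delta>0$ the following hold.
\begin{itemize}
\item[(a)] Let $F$ have mesh $r\in[\sigma\delta,\sigma^{2\kappa}\delta]$ and be $1$-close to $(\sigma,\delta)$ with error probability $\p(\sigma)$. For every $\delta'\in[\delta,r]$ there is
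\begin{align*}
\sigma'=\sigma-\sigma^{-1/3}\big(a^*\ln(\delta'/\delta)+O(1)\big)
\end{align*}
such that $F^{R}$, with $R:=\sigma^\kappa r$, is $\epsilon$-close to $(\sigma',\delta')$ with negligible error probability.
\item[(b)] For $\delta'\in[\delta,2\delta]$ and $R:=\sigma^{\kappa+1}\delta$, the medium $P^R_{\sigma,\delta}$ is $\epsilon$-close to $(\sigma-a^*\sigma^{-1/3}\ln(\delta'/\delta),\delta')$ with negligible error probability.
\end{itemize}
\end{lemma}

Since the conclusion of (a) restores its hypothesis, it can be iterated over any number of scales with no accumulation of errors. Combined with Lemma~\ref{L:cg}, this compares two cutoffs whose ratio is arbitrarily large.

\begin{proposition}\label{P:cut}
For every $\epsilon\in(0,1]$ there are $\kappa\ge7$ and $\bar\sigma$ such that for each $\sigma\ge\bar\sigma$ there is a deterministic function $\Lambda\mapsto\sigma_*=\sigma_*(\sigma,\Lambda)$, defined on an interval with left endpoint $1$, with the following properties.
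\begin{itemize}
\item[(i)] $\sigma_*=\sigma-a^*\sigma^{-1/3}\ln\Lambda$ for $\Lambda\in[1,2]$. If $\sigma_*(\sigma,\Lambda)\ge\bar\sigma+3$, then the function is defined on $[\Lambda,2\Lambda]$ and varies there by at most $3$.
\item[(ii)] Let $\delta>0$ and $\delta_*:=\Lambda\delta$. There is a deterministic $R\in[\delta_*,\sigma_*^{4\kappa}\delta_*]$ such that for every domain $\Omega$ of diameter $\rho\ge10R$, outside an event of probability
\begin{align}\label{fail}
\le(\rho/\delta_*)^2\exp(-\sigma_*^2/\ln^{10}\sigma_*),
\end{align}
we have
\begin{align*}
I(\Omega,\delta)>\sigma\quad&\Longrightarrow\quad I(\Omega^{4R},\delta_*)>\sigma_*-\epsilon\sigma_*^{-1/3},\\
I(\Omega,\delta_*)>\sigma_*+\epsilon\sigma_*^{-1/3}\quad&\Longrightarrow\quad I(\Omega^{4R},\delta)>\sigma.
\end{align*}
\item[(iii)] Outside the same event, for all $f$ with $\sup|f|\le1/R$,
\begin{align*}
I_{\xi+f}(\Omega,\delta)>\sigma\quad&\Longrightarrow\quad I_{\xi+f}(\Omega,R)>(1-\epsilon)\sigma_*,\\
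I_{\xi+f}(\Omega,R)>(1+\epsilon)\sigma_*\quad&\Longrightarrow\quad I_{\xi+f}(\Omega^{4R},\delta)>\sigma.
\end{align*}
\end{itemize}
\end{proposition}

Part (iii) is needed only for Theorem~\ref{T:2}.

\subsection{Tightness}

From now on constants may depend on the domain. We abbreviate $X_\delta(\Omega):=S(\Omega,\delta)-m_\delta$. The case $\Lambda\le2$ of Proposition~\ref{P:cut} already yields tightness.

\begin{lemma}\label{L:tight}
Let $\Omega$ be a domain.
\begin{itemize}
\item[(a)] $X_\delta(\Omega)$ stays bounded in every $L^p$, $p<\infty$, as $\delta\downarrow0$.
\item[(b)] $S(\Omega^\rho,\delta)-S(\Omega,\delta)\to0$ in $L^1$ as $(\rho,\delta)\to0$.
\item[(c)] $S(\Omega,\delta)-S(\Omega,\lambda\delta)\to\beta\ln\lambda$ in $L^1$ as $\delta\downarrow0$, for every $\lambda>0$.
\end{itemize}
\end{lemma}

We have no formula for $\sigma_*$ when $\Lambda$ is large. Nevertheless, a flow which starts at the typical value of the ratio has to remain near the typical value.

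\begin{lemma}\label{L:crit}
For every $\epsilon\in(0,1]$ there is $\bar\delta>0$ such that for all $\delta\le\delta_*\le\bar\delta$, the number $s_*:=\sigma_*(m_\delta^{3/4},\delta_*/\delta)^{4/3}$ is defined and satisfies $|s_*-m_{\delta_*}|\lesssim1$.
\end{lemma}

\subsection{Proof of Theorem~\ref{T:1}}

Fix $\Omega$ and $\epsilon\in(0,1]$. All limits are taken as $\delta_*\downarrow0$, uniformly in $\delta\le\delta_*$. Let $s_*$ be as in Lemma~\ref{L:crit}, and put $X':=S(\Omega,\delta_*)-s_*$.

\medskip

Given $t\in\R$, let $\lambda:=\exp(t/\beta)$. We apply Proposition~\ref{P:cut} with $\sigma=m_\delta^{3/4}$ to the cutoffs $\lambda\delta$ and $\lambda\delta_*$. Their ratio, and hence $\sigma_*$, does not depend on $t$. By Lemma~\ref{L:crit}, $\sigma_*^2$ is of order $\ln^{3/2}(1/\delta_*)$, so that both $R$ and the probability \eqref{fail} tend to zero. Thus, with probability tending to one,
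\begin{align*}
S(\Omega,\lambda\delta)>m_\delta\quad&\Longrightarrow\quad S(\Omega^{4R},\lambda\delta_*)>s_*-2\epsilon,\\
S(\Omega,\lambda\delta_*)>s_*+2\epsilon\quad&\Longrightarrow\quad S(\Omega^{4R},\lambda\delta)>m_\delta.
\end{align*}
By Lemma~\ref{L:tight} (b) and (c), we may drop the neighborhoods and trade the factor $\lambda$ for the shift $t$. With probability tending to one,
\begin{align*}
X_\delta(\Omega)>t+\epsilon\ \Longrightarrow\ X'>t-3\epsilon,\qquad
X'>t+3\epsilon\ \Longrightarrow\ X_\delta(\Omega)>t-\epsilon.
\end{align*}
Both $X_\delta(\Omega)$ and $X'$ are bounded in $L^2$. Using these implications for all $t$ in a large finite part of $\epsilon\Z$, we get $\PP(|X_\delta(\Omega)-X'|>5\epsilon)\to0$, and hence
\begin{align*}
\limsup\E\big|X_\delta(\Omega)-X_{\delta_*}(\Omega)-(m_{\delta_*}-s_*)\big|\le5\epsilon.
\end{align*}
For $\Omega=B_1$ both variables are centered, which gives $\limsup|m_{\delta_*}-s_*|\le5\epsilon$. So $\limsup\E|X_\delta(\Omega)-X_{\delta_*}(\Omega)|\le10\epsilon$ for every $\Omega$.

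\medskip

Since $\epsilon$ is arbitrary, $X_\delta(\Omega)$ is Cauchy in $L^1$, and by Lemma~\ref{L:tight} (a) it converges in every $L^p$. Measurability and invariance pass to the limit. Finally, \eqref{scal} follows from Lemma~\ref{L:tight} (c) and $S(\lambda\Omega,\delta)=_{\rm law}S(\Omega,\delta/\lambda)$.\qed

\section{Detailed proofs}\label{S:details}

{\sc Proof of Lemma~\ref{L:flat}.} Let $\gamma$ be a chain in the calm ball whose endpoints $u,v$ satisfy $|u-v|\ge r$. Closing it gives a curve with sides $\ge r$, so that $|W(\gamma)|\le2\eta\sigma\len(\gamma)$ and
\begin{align*}
E(\gamma)+\omega(u,v)\ge(1-3\eta)\sigma\len(\gamma).
\end{align*}
For the subdivided segment $[u,v]$ the left side is $\le(1+\eta)\sigma|u-v|$. Hence a chain which is at least as good as the segment has length $\le(1+5\eta)|u-v|$. All competitors for $d(z,z')$ lie in the calm ball. This proves the claims on $d$ and on the length. It also shows that a geodesic, and thus each of its subchains, is minimal among all chains in the ball with the same endpoints.

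\medskip

Consider a subchain with $n\ge2$ steps and chord $\ge r$. Split it into parts with $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$ steps. Each part has at least a fifth of the length. As the length exceeds the chord by a factor $\le1+5\eta$, the chord of each part is at least $1-25\eta$ times its length, and it makes an angle $\lesssim\sqrt\eta$ with the chord of the whole. In particular the chord of each part is $\ge r$; for a single step this holds by definition. Starting from the geodesic, we reach single steps after $\lesssim\ln(2|z-z'|/r)$ splittings.\qed

\medskip

{\sc Proof of Lemma~\ref{L:cg}.} $F^R$ is the minimum of $\sum F-W(\gamma)$ over a compact set of chains, and this set has a closed graph in the endpoints. So $F^R$ is lower semicontinuous and locally bounded, and (M1) is clear. A competitor has at most $4R/r$ steps, and a decomposition into triangles gives $\int|w_\gamma|\le8R^2$. Since $64Rr+8R^2\le16R^2$, (M2) follows.

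\medskip

Replacing each step of a chain for $F^R$ by its geodesic gives a chain for $F$ with the same energy, within distance $2R$ of the original vertices. This proves the first implication. For the second, cut a chain for $F$ at the first vertex at distance $\ge R$ from the previous cut, and so on. The cut points form a chain for $F^R$. By Lemma~\ref{L:flat}, each complete piece has at least the energy of the corresponding step. The energy of the remaining piece is bounded below uniformly, again by Lemma~\ref{L:flat}, after adding one step if its chord is shorter than $r$.\qed

\medskip

{\sc Proof of Lemma~\ref{L:reg}.} \emph{Proof of (a).} Let $\sigma':=\tau(\delta')$, so that $|\sigma'-\sigma|\le1$. Calmness follows from \eqref{calm}. We may take $u=0$ and $v=(l,0)$. Let $M(s,r)$ be the maximum of $W(\gamma)-sD(h)$ over the graphs $\gamma$ from $u$ to $v$ of functions $h$ which are linear on intervals of length $\ge r$. A dilation and the vertical rescaling by $s^{-2/3}$ show that $M(s,r)=_{\rm law}s^{-1/3}lA_{l/r}$.

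\medskip

On the calm event, a geodesic is a graph with slopes $\le\theta_1\lesssim K/\ln\sigma$ and intervals $\ge\delta'/2$, so that $\len-l\ge(1-\theta_1^2)D$. Every graph satisfies $\len-l\le D$. Therefore
\begin{align*}
M(\sigma',\delta')\le\sigma'l-(d+\omega)(u,v)\le M\big((1-\theta_1^2)\sigma',\delta'/2\big),
\end{align*}
provided that the maximizer for $M(\sigma',\delta')$ stays in the calm ball. If it does not, it reaches height $l$ and has $D\ge2l$. Its action is non-negative, so then $M(\sigma'/2,\delta')\ge\sigma'l$. By Theorem~\ref{T:A} this has probability $\le\exp(-\sigma^2/C)$.

\medskip

We have $\theta_1^2\ln(l/\delta')=o(1)$ and $\sigma'-a^*\sigma'^{-1/3}\ln(l/\delta')=\tau(l)+o(\sigma^{-1/3})$. So, by Theorem~\ref{T:A}, outside a negligible event $Z(u,v)$ is bounded by a variable with $\|\cdot\|_1\lesssim1$. Because of the truncation, the negligible event contributes only $o(1)$ to $\E\exp Z(u,v)$.

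\medskip

\emph{Proof of (b).} Outside a negligible event, the closeness holds for all steps in $B_{\sigma^K}$, and $I(B_{10\sigma^K},\delta)\le c\eta\sigma$ for a small universal $c$. Lemma~\ref{L:flat} for $P_{\sigma,\delta}$ then shows that $B_{\sigma^K}$ is calm for $F$. We claim that for $u=0$ and $10\le|v|\le\sigma^{K-1}$,
\begin{align*}
|d-d_{\sigma,\delta}|(u,v)\le2\sigma^{-1/3}|u-v|.
\end{align*}
For the lower bound on $d$, apply the closeness to each step of a $d$-geodesic and use the triangle inequality for $d_{\sigma,\delta}$. For the upper bound, cut a $d_{\sigma,\delta}$-geodesic into pieces with chords in $[1,2]$, which is possible since it is flat and its steps are $\le2/\sigma$. Now apply (a) with $\delta'=\delta$.\qed

\medskip

{\sc Proof of Lemma~\ref{L:unif}.} We use block coordinates and the box $\mathcal B:=[-4,4]\times[-4H,4H]$. In these coordinates $\hat\omega(u,v)$ is the integral of a standard white noise over a trapezoid. For $H=1$ its increments have variance $\lesssim|u-u'|+|v-v'|$, where for this once distances are measured in block coordinates. Moreover it vanishes if $\Delta x=0$. By Kolmogorov's criterion, Gaussian concentration and vertical scaling,
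\begin{align*}
\Gamma:=\sup_{u,v\in\mathcal B}|\hat\omega(u,v)|\,|\Delta x|^{-1/3}\qquad\mbox{satisfies}\qquad\|\Gamma\|_2\lesssim H^{1/2}.
\end{align*}

Let $n_0$ be such that $2^{-n_0}\in(\sigma^{-2}/2,\sigma^{-2}]$. For $0\le n\le n_0$, a \emph{pair of level $n$} consists of $u,v\in2^{-n}\Z^2\cap\mathcal B$ with $0<\Delta x\le100\cdot2^{-n}$ and $\alpha|\Delta y|\le2\Delta x$. There are $\lesssim H^28^n$ such pairs, and $|u-v|$ is comparable to $2^{-n}l\ge\sigma/2$. The $\|\cdot\|_1$-norm of a maximum grows at most with the logarithm of the number of terms. Hence
\begin{align*}
Z_*:=1+\Gamma+\max_n2^{-n/2}\max_{\text{level }n}Z(u,v)\qquad\mbox{satisfies}\qquad\|Z_*\|_1\lesssim H.
\end{align*}
It depends only on the noise in a strip of universal width. On the calm event, a pair of level $n$ satisfies
\begin{align}\label{link}
|\hat d-Q|(u,v)\lesssim2^{-n}\big(Z(u,v)+n+1\big)+2^{-n/3}\Gamma\lesssim2^{-n/3}Z_*.
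\end{align}
With $n=n_0$, the final bound also holds for pairs in $\mathcal B$ off the grid, if $\Delta x$ is comparable to $2^{-n_0}$ and $\alpha|\Delta y|\le2\Delta x$. Indeed, Lemma~\ref{L:flat} gives $|\hat d-Q|\lesssim\sigma^{4/3}\sigma^{-2}+2^{-n_0/3}\Gamma$ for them.

\medskip

Now let $u,v$ be as in the statement, and choose $n_1$ with $2^{-n_1}\in(\Delta x/40,\Delta x/20]$. For $n_1\le n\le n_0$ pick $u_n^\pm\in2^{-n}\Z^2$ whose abscissa is within $2^{-n-1}$ of $x_u\pm4\cdot2^{-n}$, and which is within height $2^{-n}$ of the line through $u$ and $v$. Define $v_n^\pm$ in the same way. Consider the two sequences
\begin{gather*}
u,\ u^+_{n_0},\dots,u^+_{n_1},\ v^-_{n_1},\dots,v^-_{n_0},\ v,\\
u^-_{n_1},\dots,u^-_{n_0},\ u,\ v,\ v^+_{n_0},\dots,v^+_{n_1}.
\end{gather*}
The bound \eqref{link} applies to the pair $(u^-_{n_1},v^+_{n_1})$ and to all links other than $(u,v)$. Each level occurs a bounded number of times, so these errors add up to $\lesssim Z_*(\Delta x)^{1/3}$. All links make angles $O(\alpha)$ with $v-u$. In both sequences, the sum of $Q$ over the links therefore differs from the value of $Q$ between the ends by $\lesssim\sigma^{4/3}\alpha^2\Delta x=\Delta x$.

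\medskip

The triangle inequality along the first sequence gives the upper bound for $\hat d(u,v)$, and along the second it gives the lower bound. We may take $Z_{b,H}:=CZ_*$.\qed

\medskip

{\sc Proof of Lemma~\ref{L:samp}.} For $1\le i<N$ let $n_i:=k_{i+1}-2k_i+k_{i-1}$ and $H_i:=|n_i|+2\le1/\alpha$. In the coordinates of $b_i$, the vertex $z_{i-1}$ has abscissa $-1+o(1)$ and height within $2$ of $n_i$. Additivity along the geodesic, Lemma~\ref{L:unif} and \eqref{Q} give
\begin{align*}
\tfrac18n_i^2-C\le Q(z_{i-1},z_i)+Q(z_i,z_{i+1})-Q(z_{i-1},z_{i+1})\lesssim Z_{b_i,H_i}.
\end{align*}
Hence $|n_i|\lesssim1+V_i$, where $V_i:=Z_{b_i,H_i}/H_i$.

\medskip

Now fix a deterministic sequence $(k_i)$. The variables $U_{b_i}+V_i$, with $V_0:=0$, have bounded $\|\cdot\|_1$-norms, and they split into a bounded number of independent families. By H\"older's inequality, $\E\exp(c\sum_i(U_{b_i}+V_i))\le\exp(CN)$ for a universal $c>0$. So the probability that $B_{\sigma^K}$ is calm, that $(k_i)$ belongs to a geodesic and that $\sum_iU_{b_i}>C_1N$, is at most
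\begin{align*}
\exp\Big(CN-cC_1N-C^{-1}\sum_i|n_i|\Big).
\end{align*}
The sequence is determined by $k_0=0$, by $k_1$, which takes at most $\sigma$ values, and by the $n_i$. The sum over all sequences is thus $\le\sigma\exp(-N)$ if $C_1$ is large. This is negligible because $N\ge\sigma^3$.\qed

\medskip

{\sc Proof of Lemma~\ref{L:imp}.} It suffices to bound $g$ for one fixed pair at a time, with some room in the constant. Indeed, on the calm event, moving an endpoint by a distance between $1$ and $5$ changes $d_1-d_2$ by $O(\sigma)$, by Lemma~\ref{L:flat} and the triangle inequality. So we can round to lattice points and use a union bound. By invariance we take the pair $0$, $(L,0)$, in the setting of Subsection~\ref{SS:blocks}. Let $\gamma$ be a measurably chosen $d_1$-geodesic between these points. If it is cut at some of its vertices, into pieces $(u,v)$ with $|u-v|\ge1$, then
\begin{align}\label{super}
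(d_1-d_2)\big(0,(L,0)\big)\ge\sum_{\text{pieces}}(d_1-d_2)(u,v).
\end{align}
We write $Z^1_{b,H}$ and $Z^2_{b,H}$ for the variables of Lemma~\ref{L:unif} for the two media.

\medskip

\emph{Proof of (a).} Take $l=\sigma^3$ and cut at $z_1,\dots,z_{N-1}$. By Lemma~\ref{L:unif}, the piece in the block $b_i$ contributes at least $-2\sigma^{-1/3}l(Z^1_{b_i,2}+Z^2_{b_i,2})$. For the last piece we use the bound $-C\eta\sigma l\ge-\sigma^{-1/3}L$ from Lemma~\ref{L:flat}. Lemma~\ref{L:samp} now gives $g\ge-C$. The upper bound follows by exchanging the media.

\medskip

\emph{Proof of (b).} Take $l=\sigma l_0$. Let $\mathcal G$ be the event that $B_{\sigma^K}$ is calm for both media and that the bounds in $\mathsf B(l_0,\mu^-,\mu^+)$ hold for all $u\in B_{\sigma^K}$. Its complement is negligible.

\medskip

\emph{Step 1. Favorable segments.} We fix the universal constants $q_0:=\exp(-2C_1)$, an integer $m$ with $2^{-m}\le q_0/3$, and $\nu:=1/(30m)$. For $0\le j<m$ let $x_j:=\frac13+10j\nu$. In a block $b$, let $u_j$ be the point $(x_j,0)$, and let $v_j$ be the point of the axis to its right with $|u_j-v_j|=\nu l$. Its abscissa is $x_j+\nu+o(1)$.

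\medskip

By (M1), the variables $g(u_j,v_j)$, $0\le j<m$, are independent, and their law depends neither on $j$ nor on $b$. After exchanging the media if necessary, we may therefore assume that for all $b$ and $j$,
\begin{align}\label{fav}
g(u_j,v_j)\ge\tfrac12(\mu^-+\mu^+)
\end{align}
has probability at least $\frac12$. We will improve $\mu^-$.

\medskip

By Lemma~\ref{L:unif} there is a universal $C_3$ such that for each fixed $H$, with probability at least $1-q_0/3$,
\begin{align}\label{good}
Z^1_{b,H},\ Z^2_{b,H}\le C_3H.
\end{align}
We set $M:=12C_3H+20$. The universal constant $H$ is chosen in the next step.

\medskip

\emph{Step 2. Confinement.} Assume $\mathcal G$ and \eqref{good}, and consider either medium. Let $u,v\in[0,1]\times[-1,1]$ with $\Delta x\ge1/\sigma$ and $Q(u,v)\le1$. Take a chain from $u$ to $v$ which is a graph of slope $O(\theta)$ and has energy at most $d(u,v)+M\sigma^{-1/3}l$. We claim that it stays in $\{|y|\le H\}$, and that its vertices $z$ satisfy
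\begin{align}\label{conf}
|y_z-y_u|\le C\sqrt{H(x_z-x_u)}+o(1),\quad|y_z-y_v|\le C\sqrt{H(x_v-x_z)}+o(1).
\end{align}
If the abscissa of $z$ is within $1/\sigma$ of that of an endpoint, its height is within $o(1)$ of the height of that endpoint, and \eqref{conf} follows from $Q(u,v)\le1$. For any other vertex with $|y_z|\le H$ we have $\hat d(u,z)+\hat d(z,v)\le\hat d(u,v)+M$. By Lemma~\ref{L:unif} this gives $Q(u,z)+Q(z,v)\lesssim H$, and \eqref{conf} follows from \eqref{Q}. We now fix $H$ so large that \eqref{conf} implies $|y_z|\le H-1$. Consecutive vertices differ in height by $o(1)$, so the chain never leaves $\{|y|\le H\}$.

\medskip

We need two consequences, for a small $t>0$ which does not depend on $\sigma$. First, let $u,v$ lie on the axis with $\Delta x=t^2$. For a geodesic between them the same argument gives $Q(u,z)\lesssim t^{2/3}$. Hence
\begin{align}\label{thin}
\mbox{the geodesic stays in }\{|y|\le Ct^{4/3}+o(1)\}\subset\{|y|\le t/2\}.
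\end{align}
Second, let $u',v'$ have abscissas $x_j+o(1)$ and $x_j+\nu+o(1)$, and heights $O(t)$. Then
\begin{align}\label{mod}
|\hat d(u',v')-\hat d(u_j,v_j)|\le Ct^{1/3}+o(1).
\end{align}
To see this, let $z$ be the vertex of a geodesic from $u'$ to $v'$ whose abscissa is closest to $x_j+t$. By \eqref{conf}, $|y_z|\lesssim\sqrt t$. Thus
\begin{align*}
\hat d(u_j,v')-\hat d(u',v')&\le\hat d(u_j,z)-\hat d(u',z)\\
&\le\frac{y_z^2-(y_z-y_{u'})^2}{2t}+Ct^{1/3}+o(1)\le Ct^{1/3}+o(1).
\end{align*}
The roles of $u_j$ and $u'$ can be exchanged, and the other endpoint is treated in the same way.

\medskip

\emph{Step 3. The wells.} Let $\chi\colon\R\to[0,1]$ be a fixed smooth function which equals $1$ on $[-\frac12,\frac12]$ and vanishes outside $[-1,1]$. For a \emph{marked block} $\bb=(b,j)$ we define, in the coordinates of $b$,
\begin{gather*}
J:=[x_j-2t^2,\,x_j-t^2],\qquad J':=[x_j+\nu+t^2,\,x_j+\nu+2t^2],\\
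V(x,y):=Mt^{-2}\,\mathbf 1_{J\cup J'}(x)\,\chi(y/t),\qquad f_\bb:=-\sigma^{1/3}l^{-1}\partial_yV.
\end{gather*}
The norm of $f=f_\bb$ in $L^2(\R^2)$ depends only on $t$, and $\sup|f|\le C(t)\sigma^{1/3}/l$. Let $\gamma'$ be a chain from $u$ to $v$, for either medium, which is a graph of slope $O(\theta)$. By Stokes' theorem and (M2),
\begin{align}\label{shift}
E_{\xi+f}(\gamma')=E_\xi(\gamma')-\sigma^{-1/3}l\big(\mathcal R(\gamma')+o(1)\big)+\phi(v)-\phi(u),
\end{align}
where $\mathcal R(\gamma'):=\int_{\gamma'}V\,dx\in[0,2M]$ and $\phi$ depends neither on $\gamma'$ nor on the medium. Indeed, for mesh $r$ only $\lesssim l/r$ steps are affected in (M2), and their total contribution is $\le C(t)\sigma^{1/3}=o(\sigma^{-1/3}l)$.

\medskip

Let $A_\bb$ be the event that $\mathcal G$ holds, that $b$ is a block of $\gamma$, that \eqref{fav} and \eqref{good} hold, and that
\begin{align}\label{dens}
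\textstyle\int f_\bb\,\xi\le C_4\big(\int f_\bb^2\big)^{1/2}.
\end{align}
Here the universal $C_4$ is such that \eqref{dens} fails with probability $\le q_0/(3m)$. Let $A'_\bb$ be the event that $\mathcal G$ holds and that the vertices $u',v'$ of $\gamma$ closest in abscissa to $x_j$ and $x_j+\nu$ satisfy
\begin{align}\label{gain}
|y_{u'}|,\,|y_{v'}|\le1\qquad\mbox{and}\qquad g(u',v')\ge\mu^-+\epsilon/4.
\end{align}
Finally let $Y:=\big(g(0,(L,0))-\mu^-\big)L/l$. We claim that if $t=t(\epsilon)$ is small,
\begin{align}\label{force}
\xi\in A_\bb,\ \ \xi+f_\bb\in\mathcal G\quad\Longrightarrow\quad\xi+f_\bb\in A'_\bb,\ \ |Y_{\xi+f_\bb}-Y_\xi|\le3M.
\end{align}

The bound on $Y$ follows from \eqref{shift}, since for both noises all geodesics are flat graphs. For the rest, let $b=b_i$. We replace the part of $\gamma$ between $z_i$ and $z_{i+1}$ by five $d_1$-geodesics for $\xi$, which pass through the four points of the axis above the endpoints of $J$ and $J'$. By \eqref{Q} and \eqref{good}, this raises $\sigma^{1/3}E_\xi/l$ by at most $18+12C_3H=M-2$. By \eqref{thin}, the new chain has $\mathcal R=2M$.

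\medskip

Let $\tilde\gamma$ be the chosen $d_1$-geodesic for $\xi+f_\bb$. Comparing it with that chain by means of \eqref{shift}, we find
\begin{align*}
0\le\frac{\sigma^{1/3}}l\big(E_\xi(\tilde\gamma)-E_\xi(\gamma)\big)\le M-2-2M+\mathcal R(\tilde\gamma)+o(1).
\end{align*}
This has two consequences. On the one hand $\mathcal R(\tilde\gamma)>M$. So $\tilde\gamma$ visits both wells, and it has vertices of height $O(t)$ with abscissas within $o(1)$ of $J$ and of $J'$. On the other hand, for the noise $\xi$, the chain $\tilde\gamma$ is minimal up to $M\sigma^{-1/3}l$, and so is its part between these two vertices. By \eqref{conf}, its vertices $u',v'$ have heights $O(t)$.

\medskip

A flat graph from $u'$ to $v'$ has $\mathcal R=0$. So by \eqref{shift} the shift changes $g(u',v')$ only by $o(1)$. Since $\hat d_1-\hat d_2=g\,|u-v|/l$, we obtain from \eqref{mod} for both media and from \eqref{fav}
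\begin{align*}
g_{\xi+f_\bb}(u',v')\ge\mu^-+\epsilon/2-Ct^{1/3}-o(1).
\end{align*}
This proves \eqref{force}.

\medskip

\emph{Step 4. Counting.} Call a block bad if there is no $j$ for which \eqref{fav}, \eqref{good} and \eqref{dens} hold. This has probability $\le q_0$ and depends only on the noise in the strip of the block. Lemma~\ref{L:samp}, with $U_b:=2C_1\mathbf 1_{\{b\text{ bad}\}}$, shows that outside a negligible event
\begin{align}\label{many}
\textstyle\sum_\bb\mathbf 1_{A_\bb}\ge N/2.
\end{align}

On $\mathcal G$, let $N'$ be the number of indices $i$ for which some event $A'_{(i,k,k'),j}$ occurs. Given $i$ and $j$, the first condition in \eqref{gain} leaves a bounded number of choices for $(k,k')$. Hence $\sum_\bb\mathbf 1_{A'_\bb}\lesssim N'$. We now cut $\gamma$ at one pair $u',v'$ for each of these $N'$ indices. All pieces have chords between $l_0$ and $L$, so they satisfy $g\ge\mu^-$, and the chords add up to $(1+O(\eta))L$. By \eqref{super} and \eqref{gain}, $Y\ge\nu\epsilon N'/5-C\eta N$. Therefore, on $\mathcal G$,
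\begin{align}\label{few}
\textstyle\sum_\bb\mathbf 1_{A'_\bb}\lesssim\epsilon^{-1}(Y+C\eta N).
\end{align}

By \eqref{dens} and the Cameron--Martin formula, $\PP(A)\le C(t)\PP(A+f_\bb)$ for every event $A\subset A_\bb$. We combine this with \eqref{many}, \eqref{force} and \eqref{few}. For $s\ge0$, up to negligible terms,
\begin{align*}
\frac N2\,\PP(Y\le s)&\le\sum_\bb\PP\big(A_\bb\cap\{Y\le s\}\big)\le C(t)\sum_\bb\PP\big(A'_\bb\cap\{Y\le s+3M\}\big)\\
&\le C(t)\,\epsilon^{-1}(s+3M+\eta N)\,\PP(Y\le s+3M).
\end{align*}
So there is $c=c(\epsilon)>0$ such that for $0\le s\le4cN$,
\begin{align*}
\PP(Y\le s)\le\tfrac12\PP(Y\le s+3M)+\sigma^{K'}\p(\sigma).
\end{align*}
We iterate this $\lfloor cN/(3M)\rfloor$ times, starting from $s=3cN$. As $N\ge\sigma^3$, the event $\{Y\le3cN\}$ is negligible. Outside of it $g(0,(L,0))\ge\mu^-+2c$. This holds for every $L\in[\sigma^4l_0,\sigma^{K-2}]$, and (b) follows.\qed

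\medskip

{\sc Proof of Lemma~\ref{L:step}.} We take $K:=2\kappa+5$.

\medskip

\emph{Proof of (a).} By scaling let $r=1$. By Lemma~\ref{L:reg}, both $F$ and $P_{\tau(\delta'),\delta'}$ are regular. Let $\mu$ be given by Proposition~\ref{P:contr} with tolerance $\epsilon/4$, and set $\sigma':=\tau(\delta')+\mu\sigma^{-1/3}$. By \eqref{tension}, outside a negligible event, $|d-d_{\sigma',\delta'}|\le(\epsilon/4+o(1))\sigma^{-1/3}|z-z'|$ on all steps of $F^R$ with $z\in B_R$.

\medskip

\emph{Proof of (b).} By scaling let $\delta=1/\sigma$, so that $R=\sigma^\kappa$. Put $\lambda:=\delta'/\delta$, and let $d^{(k)}$ be the distance of the polygon medium with cutoff $\lambda^k\delta$ and tension $\tau(\lambda^k\delta)$. Let $\mu$ be given by Proposition~\ref{P:contr} for $d^{(0)}$ and $d^{(1)}$, with tolerance $\epsilon/4$. It suffices to show $|\mu|\le\epsilon/2$.

\medskip

Fix $n\in\mathbb N$ and a pair with $|u-v|=\sigma^{\kappa+1}$. By scale invariance and \eqref{tension}, with probability $1-o(1)$,
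\begin{align*}
\Big|\sigma^{1/3}\frac{(d^{(k)}-d^{(k+1)})(u,v)}{|u-v|}-\mu\Big|\le\frac\epsilon4+o(1)\qquad\mbox{for all }0\le k<n.
\end{align*}
We sum over $k$. By Lemma~\ref{L:reg} (a), $|d^{(0)}-d^{(n)}|(u,v)\lesssim\sigma^{-1/3}|u-v|$ with probability at least $\frac12$. Hence $|\mu|\le\epsilon/4+o(1)+C/n$, and we choose $n$ large.\qed

\medskip

{\sc Proof of Proposition~\ref{P:cut}.} Let $\kappa$ be as in Lemma~\ref{L:step}, and let $\bar\sigma$ be large. We start from $\sigma_0:=\sigma$, $\delta_0:=\delta$, $r_0:=\sigma^\kappa\delta$ and $F_0:=P^{r_0}_{\sigma,\delta}$. As long as $\sigma_j\ge\bar\sigma$, we set
\begin{align*}
\delta_{j+1}:=r_j,\qquad r_{j+1}:=\sigma_j^\kappa r_j,\qquad F_{j+1}:=F_j^{r_{j+1}},
\end{align*}
and we let $\sigma_{j+1}$ be the tension given by Lemma~\ref{L:step} (a) for $\delta'=\delta_{j+1}$. Since $\sigma_j\le\delta_{j+1}/\delta_j\le\sigma_j^{2\kappa}$, we have $\sigma_j^{-1/3}\le\sigma_j-\sigma_{j+1}\le1$, and thus
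\begin{align}\label{grow}
\p(\sigma_{j+1})\ge\exp(\sqrt{\sigma_j})\,\p(\sigma_j).
\end{align}
This factor absorbs every power of $\sigma_j$. So $F_{j+1}$ is $1$-close to $(\sigma_{j+1},\delta_{j+1})$ with error probability $\p(\sigma_{j+1})$, and the construction continues.

\medskip

For $\Lambda>2$, let $j$ be such that $\delta_*\in(\delta_j,\delta_{j+1}]$. We let $\sigma_*$ be the tension given by Lemma~\ref{L:step} (a) for $F_j$ and $\delta'=\delta_*$, and we set $R:=r_{j+1}$ and $F_*:=F_{j+1}$. For $\Lambda\le2$ we take $\sigma_*$, $R$ and $F_*:=P^R_{\sigma,\delta}$ from Lemma~\ref{L:step} (b). By scale invariance, $\sigma_*$ can be chosen to depend only on $\sigma$ and $\Lambda$. Since $|\sigma_*-\sigma_j|\le1$, (i) follows.

\medskip

In both cases $F_*$ arises from $P_{\sigma,\delta}$ by successive coarse-grainings. Consider the event on which
\begin{itemize}
\item at each of these coarse-grainings, the balls required in Lemma~\ref{L:cg} are calm for all $z\in\Omega$;
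\item the balls $B_{10R}(z)$, $z\in\Omega$, are calm for $P_{\sigma_*,\delta_*}$;
\item $|F_*-P^R_{\sigma_*,\delta_*}|\le\epsilon\sigma_*^{-1/3}|z-z'|$ on all steps in $\Omega$.
\end{itemize}
By Lemma~\ref{L:reg} and a covering, level $i$ fails with probability $\le(\rho/\delta_i)^2\sigma_i^{K'}\p(\sigma_i)$. By \eqref{grow}, these bounds grow at least geometrically in $i$. The total is thus at most $(\rho/\delta_*)^2\sigma_*^{K'}\p(\sigma_*+1)$, with a larger $K'$, and this is below \eqref{fail}.

\medskip

On this event, Lemma~\ref{L:cg} shows that instability of $P_{\sigma,\delta}$ in $\Omega$ implies instability of $F_*$ in $\Omega$, which in turn implies instability of $P_{\sigma,\delta}$ in $\Omega^{4R}$. The same holds for $P_{\sigma^\pm,\delta_*}$ and $P^R_{\sigma^\pm,\delta_*}$, where $\sigma^\pm:=\sigma_*\pm\epsilon\sigma_*^{-1/3}$. A chain is at least as long as its chord, so that
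\begin{align*}
P^R_{\sigma^-,\delta_*}\le F_*\le P^R_{\sigma^+,\delta_*}\qquad\mbox{on all steps in }\Omega.
\end{align*}
Together with \eqref{unst} this gives (ii).

\medskip

Now let $\sup|f|\le1/R$. In a ball of radius $\le10R$, the shift changes $W/\len$ by $O(1)$. By (M2) it changes each of our media by $O(|z-z'|)$. So all the above balls remain calm, with $\eta$ doubled. Moreover, by Lemma~\ref{L:flat}, $P_{(1-\epsilon)\sigma_*,R}\le F_*\le P_{(1+\epsilon)\sigma_*,R}$ on the steps in $\Omega$, also for the noise $\xi+f$. Now (iii) follows in the same way.\qed

\medskip

{\sc Proof of Lemma~\ref{L:tight}.} We may assume that $0$ is an interior point of $\Omega$. By Theorem~\ref{T:A} and monotonicity in the domain, for small $\delta$, the ratio $I(\Omega,\delta)$ is within a factor $2$ of $(\beta\ln(1/\delta))^{3/4}$ outside an event of probability $\delta$. Moreover
\begin{align}\label{crude}
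\PP(S(\Omega,\delta)>s)\le\exp(-s^{3/2}/C)\qquad\mbox{for }s\ge C\ln(1/\delta).
\end{align}
Fix $\lambda\in[1,2]$ and $\epsilon>0$. We apply Proposition~\ref{P:cut}, with $\Lambda=\lambda$ and tolerance $\min\{\epsilon/2,1\}$, to all $\sigma$ of order $\ln^{3/4}(1/\delta)$ in a grid of spacing $1/\ln(1/\delta)$. By (i), $\sigma_*^{4/3}=\sigma^{4/3}-\beta\ln\lambda+o(1)$. So for small $\delta$, outside an event of probability $C\delta$,
\begin{align}\label{short}
\begin{split}
S(\Omega,\delta)&\le S(\Omega^{\sqrt\delta},\lambda\delta)+\beta\ln\lambda+\epsilon,\\
S(\Omega,\lambda\delta)+\beta\ln\lambda&\le S(\Omega^{\sqrt\delta},\delta)+\epsilon.
\end{split}
\end{align}

For $\lambda\in(1,\sqrt2]$ we have $S(\lambda\Omega,\delta)=_{\rm law}S(\Omega/\lambda,\delta/\lambda^2)$, and a small neighborhood of $\Omega/\lambda$ lies in $\Omega$. So the first line of \eqref{short} gives, for all $s$ and for small $\delta$,
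\begin{align}\label{dil}
\PP\big(S(\lambda\Omega,\delta)>s+3\beta\ln\lambda\big)\le\PP\big(S(\Omega,\delta)>s\big)+C\delta.
\end{align}
By iteration this extends to every fixed $\lambda>1$, with $C$ depending on $\lambda$. Integrating in $s$ and using \eqref{crude}, we obtain
\begin{align}\label{dilE}
0\le\E S(\lambda\Omega,\delta)-\E S(\Omega,\delta)\le3\beta\ln\lambda+o(1).
\end{align}
This proves (b).

\medskip

For (a), let $\Phi$ be the distribution function of $S(B_1,\delta)$ and $c_0:=3\beta\ln2$. The ball $B_2$ contains two disjoint unit balls, which carry independent noises. So \eqref{dil} implies
\begin{align*}
\Phi(s)-C\delta\le\Phi(s+c_0)^2.
\end{align*}
If $s+c_0$ is below the median, this gives $\Phi(s)\le\frac12\Phi(s+c_0)+C\delta$. If $s$ is above the median, it gives $1-\Phi(s+c_0)\le\frac23(1-\Phi(s))+C\delta$. Hence $S(B_1,\delta)$ deviates from its median by more than $s$ with probability $\le C\exp(-s/C)+C\delta$. With \eqref{crude} this proves (a) for $B_1$. By scaling and \eqref{dilE} it holds for every ball, and by monotonicity for every domain.

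\medskip

Finally, (c) follows for $\lambda\in[1,2]$ from \eqref{short}, (a) and (b), and then for all $\lambda$ by iteration.\qed

\medskip

{\sc Proof of Lemma~\ref{L:crit}.} By Lemma~\ref{L:tight}, $m_{\delta/\rho}-m_\delta\to\beta\ln\rho$ for every $\rho>0$. Since $S(B_\rho,\delta)=_{\rm law}S(B_1,\delta/\rho)$, there is a universal $\rho_0$ such that for small $\delta$
\begin{align*}
\PP\big(S(B_{\rho_0},\delta)>m_\delta\big)\ge0.9,\qquad\PP\big(S(B_{1/\rho_0},\delta)\le m_\delta\big)\ge0.9.
\end{align*}
Suppose that at some $\delta_*\in[\delta,\bar\delta]$ the value $\sigma_*$ is defined and lies within a factor $2$ of $m_{\delta_*}^{3/4}$. If $\bar\delta$ is small, then $R$ and \eqref{fail} are small, and Proposition~\ref{P:cut} (ii) gives
\begin{align*}
\PP\big(S(B_{2\rho_0},\delta_*)>s_*-2\big)\ge0.8,\qquad\PP\big(S(B_{1/(2\rho_0)},\delta_*)\le s_*+2\big)\ge0.8.
\end{align*}
By Lemma~\ref{L:tight} (a), $|s_*-m_{\delta_*}|\lesssim1$. By Proposition~\ref{P:cut} (i), the supposition then holds on all of $[\delta_*,2\delta_*]$. It holds at $\delta_*=\delta$, so we conclude by induction.\qed

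\medskip

{\sc Proof of Corollary~\ref{C:1}.} We have $I(\Omega,\delta)=(m_\delta+X_\delta(\Omega))^{3/4}$, and $|(1+x)^{3/4}-1-\frac34x|\lesssim x^2$ for $x\ge-1$. So Theorem~\ref{T:1} gives
\begin{align}\label{J}
J_\delta:=\ln^{1/4}(1/\delta)\big(I(\Omega,\delta)-m_\delta^{3/4}\big)\longrightarrow J:=\tfrac34\beta^{-1/4}X(\Omega)\quad\mbox{in every }L^p.
\end{align}
For $\Omega=B_1$ the limit is centered. It is not constant, by Theorem~\ref{T:2}.\qed

\medskip

{\sc Proof of Theorem~\ref{T:2}.} Throughout, $\sigma:=m_\delta^{3/4}$, and $\sigma_*$, $R$ are those of Proposition~\ref{P:cut} and Lemma~\ref{L:crit}. All bounds are uniform in $\delta\le\delta_*$, so they pass to the limit $\delta\downarrow0$ by Theorem~\ref{T:1}. The symbol $o(1)$ refers to $t\uparrow\infty$.

\medskip

\emph{Proof of \eqref{right}.} Let $\rho:=\exp(-t/\beta)$, so that $\PP(X>t)=\PP(X(B_\rho)>0)$ by \eqref{scal}. Fix $\epsilon\in(0,1]$ and take $\delta_*:=\rho t^{-5\kappa}$. Then $\sigma_*=(1+o(1))t^{3/4}$ and $R\le\rho/t^2$. By Proposition~\ref{P:cut} (ii),
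\begin{align*}
\PP\big(I(B_\rho,\delta)>\sigma\big)\le4t^{10\kappa}\exp(-\sigma_*^2/\ln^{10}\sigma_*)+\PP\big(I(B_{2\rho},\delta_*)>\sigma_*/2\big).
\end{align*}
By Theorem~\ref{T:A}, the last term is $\le\exp(-\sigma_*^2/C)$. This gives the upper bound.

\medskip

For the lower bound let $f:=2(1+3\epsilon)\sigma_*\rho^{-1}\mathbf 1_{B_\rho}$, so that $\sup|f|\le1/R$. Take a positively oriented regular polygon in $B_\rho$, with a number of sides depending only on $\epsilon$, whose ratio of area to length is $\ge(1-\epsilon/10)\rho/2$. For the noise $\xi+f$, its ratio $W/\len$ is a Gaussian of variance $\le1$ and mean $\ge(1+2\epsilon)\sigma_*$. By Proposition~\ref{P:cut} (iii), $I_{\xi+f}(B_{2\rho},\delta)>\sigma$ with probability at least $\frac12$. The Cameron--Martin formula yields
\begin{align*}
\PP\big(I(B_{2\rho},\delta)>\sigma\big)\ge\exp\Big(-\big(\tfrac12+o(1)\big)\int f^2\Big)=\exp\big(-(2\pi(1+3\epsilon)^2+o(1))t^{3/2}\big).
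\end{align*}
So the same bound holds for $\PP(X\ge t-\beta\ln2)$, and $\epsilon$ is arbitrary.

\medskip

\emph{Proof of \eqref{left}.} Now let $\rho:=\exp(t/\beta)$, so that $\PP(X\le-t)=\PP(X(B_\rho)\le0)$. By \eqref{scal} there is $\rho_1$ with $\PP(X(B_{\rho_1})\le0)\le\frac12$. The ball $B_\rho$ contains $\ge\rho^2/C$ disjoint balls of radius $\rho_1$. By monotonicity and independence, $\PP(X\le-t)\le\exp(-\rho^2/C)$.

\medskip

For the lower bound, fix a small $\zeta>0$ and take $\epsilon:=\frac12$ and $\delta_*:=\rho^{-\zeta}$. Then $\sigma_*=(1+o(1))(\zeta t)^{3/4}$, and \eqref{fail} is $o(1)$ for $\Omega=B_\rho$. Consider the grid of spacing $\ell:=\sigma_*R$. Let $\Pi\xi$ be the function which equals the average of $\xi$ on each grid square meeting $B_{2\rho}$, and vanishes elsewhere. By Theorem~\ref{T:A} and a union bound, with probability $1-o(1)$,
\begin{align}\label{loc}
\ell\sup|\Pi\xi|\le C\sqrt t\qquad\mbox{and}\qquad I(B_{100\ell}(z),R)\le C\sqrt t\quad\mbox{for all }z\in B_{2\rho}.
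\end{align}
We claim that \eqref{loc} implies $I_{\xi-\Pi\xi}(B_\rho,R)\lesssim\sqrt t$.

\medskip

Let $\gamma$ be a closed curve in $B_\rho$ with sides in $[R,2R]$. If $\len(\gamma)<\ell$, then \eqref{loc} applies directly. Otherwise cut $\gamma$ at vertices into arcs with lengths in $[\ell,3\ell]$. Join each cut point to a grid point at a distance in $[\ell,3\ell]$, and join consecutive grid points by shortest grid paths. This writes $\gamma$ as the sum of a closed grid path and of at most $\len(\gamma)/\ell$ loops of length $\le30\ell$ with sides $\ge R$. The noise $\xi-\Pi\xi$ of the grid path vanishes. By \eqref{loc}, that of each loop is $\lesssim\sqrt t\,\ell$. This proves the claim.

\medskip

Let $\psi$ be any function that is constant on the grid squares, with $\sup|\psi|\le1/\rho$. Since $\sqrt t=o(\sigma_*)$, the shift $f:=\psi-\Pi\xi$ satisfies $\sup|f|\le1/R$ and $I_{\xi+f}(B_\rho,R)\le\sigma_*/2$. By Proposition~\ref{P:cut} (iii), with probability at least $\frac12$,
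\begin{align*}
I_{\xi-\Pi\xi+\psi}(B_\rho,\delta)\le\sigma\qquad\mbox{for all such }\psi.
\end{align*}
This event depends only on $\xi-\Pi\xi$, which is independent of $\Pi\xi$. As $\rho^{-\zeta}\le\ell\le1$,
\begin{align*}
\PP\big(I(B_\rho,\delta)\le\sigma\big)\ge\tfrac12\PP\big(\sup|\Pi\xi|\le1/\rho\big)\ge\tfrac12\Big(\frac{\ell}{C\rho}\Big)^{C\rho^2/\ell^2}\ge\exp(-\rho^{2+3\zeta}).
\end{align*}
Since $\zeta$ is arbitrary, \eqref{left} follows.\qed

\medskip

{\sc Proof of Theorem~\ref{T:3}.} Let $J_\delta$ and $J$ be as in \eqref{J}, and let $G_\delta(f)$ be the quantity in the statement. By the Cameron--Martin theorem, $J_\delta(\xi+sf)\to J(\xi+sf)$ in probability for every $s\in\R$. The functions $s\mapsto J_\delta(\xi+sf)$ are convex. So along a subsequence they converge almost surely for all $s$, and $J$ has a version which is convex on almost every line in the direction $f$. On each such line it fails to be differentiable at no more than countably many points. Conditioning on the part of $\xi$ orthogonal to $f$, we see that the derivative $G(f)$ at $s=0$ exists almost surely.

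\medskip

Using $\gamma_\delta$ as a competitor for the shifted noise, we get for every $s$
\begin{align*}
J_\delta(\xi+sf)\ge J_\delta(\xi)+sG_\delta(f)-o(1)\qquad\mbox{in probability.}
\end{align*}
Letting first $\delta\downarrow0$, and then $s\to0$ from both sides, gives $G_\delta(f)\to G(f)$.

\medskip

If $G$ vanishes on $\mathcal D$, convexity gives $J(\xi)=\inf_{f\in\mathcal D}J(\xi+f)$. This infimum is invariant under shifts by the dense subspace $\mathcal D$, so it is almost surely constant by the zero-one law for Gaussian measures \cite[Section 2.5]{B}. By \eqref{left} and monotonicity in the domain, $J$ is not bounded below, so the constant is $-\infty$. As $J$ is finite, $G$ vanishes on $\mathcal D$ with probability zero.\qed

\end{document}
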